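\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[hidelinks]{hyperref}
\usepackage{dsfont}

\newcommand{\one}{\mathds{1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}

\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\inter}{int}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
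\newtheorem{remark}[theorem]{Remark}

\title{Riesz spectra of smooth domains and the Euler characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{42C15, 52C22, 57R40}
\keywords{Riesz spectra, exponential systems, smooth domains, Euler characteristic, multi-tiling, Cantor sets}

\begin{document}

\begin{abstract}
We determine which smooth compact domains in $\R^d$, $d \geq 2$, are isotopic to a domain with a Riesz basis of exponentials. In even dimensions they are exactly the domains with Euler characteristic zero, and in odd dimensions there is no restriction. The obstruction applies to all $C^2$ boundaries. Thus no simply connected planar domain with $C^2$ boundary has such a basis, whereas some smoothly embedded ball in $\R^3$ has one. We also exclude, in all these dimensions, every domain with real-analytic boundary. Finally, we show that a bounded open or closed set with a Riesz basis of exponentials has boundary of measure zero, so that no Cantor set of positive measure has one.
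\end{abstract}

\maketitle

\section{Introduction and main results}\label{sec:intro}

Let $S \subset \R^d$ be a bounded measurable set of positive measure.
A countable set $\Lambda \subset \R^d$ is a \emph{Riesz spectrum} for $S$ if the functions $e^{2\pi i \lambda \cdot x}$, $\lambda \in \Lambda$, form a Riesz basis of $L^2(S)$.
By a \emph{domain} we mean a nonempty compact $d$-dimensional submanifold of $\R^d$ with boundary, not necessarily connected.
It is \emph{smooth} if its boundary is of class $C^\infty$.
An \emph{isotopy} is a smooth family of diffeomorphisms of $\R^d$ that starts at the identity and is supported in a compact set.
Two sets are \emph{isotopic} if an isotopy carries one onto the other.
The Euler characteristic of a domain $S$ is denoted by $\chi(S)$.

Lyubarskii and Rashkovskii \cite{LR} found Riesz spectra for a class of centrally symmetric convex polygons, and Debernardi and Lev \cite{DL} did so for all centrally symmetric convex polytopes whose faces are all centrally symmetric.
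Kozma and Nitzan treated finite unions of intervals \cite{KN15} and of axis-parallel boxes \cite{KN16}.
Grepstad and Lev \cite{GL} and Kolountzakis \cite{Ko} showed that a bounded set has a Riesz spectrum if its translates by a lattice cover almost every point the same number of times.

The first set without a Riesz spectrum is due to Kozma, Nitzan, and Olevskii \cite{KNO}.
The problem for the disk, and for round balls in $\R^d$, $d\geq2$, was solved in the negative by Ortega-Cerd\`a \cite{OC} and, independently, by Wan \cite{Wan}.
Ortega-Cerd\`a excluded all convex domains with $C^2$ boundary, and gave a criterion for sets whose boundary has negligible overlap with its own translates.
Wan excluded spherical shells and finite unions of balls.
Lee \cite{Lee} developed a discrete form of the method of \cite{OC} and applied it to unions of intervals whose endpoints accumulate at one point.

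These results leave open what happens for general smooth domains, where curved parts of the boundary may be translates of one another.
Can a smooth deformation of the disk, or of the ball, have a Riesz spectrum?
More generally, which topological types of smooth domains can have one?
We answer both questions in every dimension.

\begin{theorem}\label{thm:main}
Let $d \geq 2$.
\begin{enumerate}
\item[(a)] If $d$ is even and a domain $S \subset \R^d$ with $C^2$ boundary has a Riesz spectrum, then $\chi(S) = 0$.
\item[(b)] Let $D \subset \R^d$ be a smooth domain. If $d$ is odd or $\chi(D) = 0$, then $D$ is isotopic to a smooth domain with a Riesz spectrum.
\end{enumerate}
Hence a smooth domain $D$ is isotopic to a domain with a Riesz spectrum if and only if $d$ is odd or $\chi(D) = 0$.
\end{theorem}

In particular, a connected planar domain with $C^2$ boundary can have a Riesz spectrum only if it has exactly one hole.
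A smoothly embedded ball with a Riesz spectrum exists in $\R^d$ precisely when $d$ is odd.
Part (a) involves no assumption on convexity or curvature, but some smoothness is needed, as the cube shows.

Our second result concerns the two ends of the regularity scale, where the topology plays no role.

\begin{theorem}\label{thm:extremes}
A bounded set $S \subset \R^d$ of positive measure has no Riesz spectrum in either of the following cases:
\begin{enumerate}
\item[(a)] $d \geq 2$ and $S$ is a domain with real-analytic boundary;
\item[(b)] $d \geq 1$, the set $S$ is open or closed, and $\partial S$ has positive Lebesgue measure.
\end{enumerate}
\end{theorem}

Part (a) shows that the domains in Theorem~\ref{thm:main}(b) can never be made analytic; for connected boundaries it already follows from the criterion in \cite{OC}.
Part (b) applies to every compact nowhere dense set of positive measure.
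Kolountzakis, Lev, and Matolcsi \cite{KLM} studied Cantor sets of positive measure and asked whether a bounded nowhere dense set can have an orthogonal basis of exponentials.
On the line this is ruled out by the periodicity theorem of Iosevich and Kolountzakis \cite{IK}.
Part (b) gives a negative answer for closed sets in all dimensions, even for Riesz bases.

The nonexistence proofs use the stationary projection method of Ortega-Cerd\`a \cite{OC}, in the form given to it by Lee \cite{Lee}.
A Riesz spectrum yields spectral projections $P_t$ of a shift, almost all of which are within a fixed distance $\rho < 1$ of one projection $Q$.
In \cite{OC,Lee}, two limits of the $P_t$ have strictly nested ranges, and this is a contradiction.
For a general smooth domain the two limits at a boundary point need not be nested.
We show that at typical points of nonzero curvature they differ by an operator of finite rank, and we compare dimensions.
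If the shift is ergodic, these dimensions count boundary points.
The outcome is a pairing of boundary points with opposite normals and opposite curvatures (Proposition~\ref{prop:pairing}).
In even dimensions such a pairing forces the Gauss map to have degree zero.
For the converse, we deform $D$ until its boundary cancels itself modulo $\Z^d$, and then apply \cite{GL}.

Section~\ref{sec:prelim} collects facts on projections, perturbation of frequencies, multi-tiling, and topology.
The nonexistence results are proved in Section~\ref{sec:necessity}, and the construction is carried out in Section~\ref{sec:sufficiency}.
Section~\ref{sec:conclusion} describes the scope of the results.

\section{Preliminaries}\label{sec:prelim}

The set $\Lambda$ is a Riesz spectrum for $S$ exactly when the synthesis operator
$\mathcal{T} c = \sum_{\lambda} c_\lambda e^{2\pi i \lambda \cdot x}$
extends to an isomorphism of $\ell_2(\Lambda)$ onto $L^2(S)$.
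The existence of a Riesz spectrum is unaffected by translating or dilating $S$.

Part (a) of the next lemma is classical and is used in \cite{OC,Lee}.
Part (b) is an elementary instance of the index of a pair of projections \cite{ASS}.

\begin{lemma}\label{lem:projections}
Let $P$ and $Q$ be orthogonal projections on a Hilbert space.
\begin{enumerate}
\item[(a)] We have $\|P - Q\| < 1$ if and only if $P$ maps $\ran Q$ isomorphically onto $\ran P$.
\item[(b)] Let $F_+$ and $F_-$ be orthogonal projections of finite rank with $P F_\pm = 0$.
If $\|P + F_\pm - Q\| < 1$ for both signs, then $\rank F_+ = \rank F_-$.
\end{enumerate}
\end{lemma}

\begin{proof}
The orthogonal decomposition $(P-Q)f = P(I-Q)f - (I-P)Qf$ gives
\[
 \|P-Q\| = \max\{\|(I-Q)P\|, \|(I-P)Q\|\}.
\]
By Pythagoras' theorem, this is less than $1$ if and only if the map $P : \ran Q \to \ran P$ and its adjoint $Q : \ran P \to \ran Q$ are both bounded below. This proves (a).

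In (b), part (a) shows that $Q$ maps $\ran P \oplus \ran F_\pm$ bijectively onto $\ran Q$.
Both ranks therefore equal the codimension of $Q(\ran P)$ in $\ran Q$.
\end{proof}

As in \cite{Lee}, Paley--Wiener stability reduces the problem to integer frequencies.

\begin{lemma}\label{lem:rounding}
If a bounded set $S \subset \R^d$ has a Riesz spectrum, then after a translation and a positive dilation we have $\overline{S} \subset (0,1)^d$, and $S$ has a Riesz spectrum contained in $\Z^d$.
\end{lemma}

\begin{proof}
We may assume that $\overline S \subset (0,1)^d$. Let $\Lambda$ be a Riesz spectrum and $N$ a positive integer.
For $\lambda \in \Lambda$ let $\lambda'$ be a nearest point of $N^{-1}\Z^d$.
Let $A_j$ be the diagonal operator with entries $\lambda_j' - \lambda_j$, and let $X_j$ be multiplication by $x_j$.
The synthesis operator of the family $(\lambda')_{\lambda \in \Lambda}$ is
\[
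 \mathcal{T}' = \sum_{\alpha} \frac{(2\pi i)^{|\alpha|}}{\alpha!} X^\alpha \mathcal{T} A^\alpha ,
\]
where $\alpha$ runs over all multi-indices.
Thus $\|\mathcal{T}' - \mathcal{T}\| \leq (e^{\pi d/N} - 1)\|\mathcal{T}\|$, and $\mathcal{T}'$ is an isomorphism for large $N$.
The points $N\lambda'$ are then distinct and form a Riesz spectrum for $N^{-1}S$.
\end{proof}

For a compactly supported function $u$ on $\R^d$, write $\per u(x) = \sum_{k \in \Z^d} u(x+k)$.

\begin{lemma}[Grepstad and Lev \cite{GL}; see also \cite{Ko}]\label{lem:multitile}
Let $S \subset \R^d$ be a bounded set of positive measure whose boundary has measure zero.
If $\per \one_S$ is almost everywhere constant, then $S$ has a Riesz spectrum.
\end{lemma}

For a domain $S$ with $C^2$ boundary $\Sigma$, let $\nn : \Sigma \to \Sph^{d-1}$ be the outer unit normal, or Gauss map.
Its differential $W_x$ at $x$ is a symmetric operator on $\nn(x)^\perp$, whose eigenvalues are the principal curvatures.
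We use three standard facts.

\begin{enumerate}
\item[(T1)] The degree of $\nn$ is $\chi(S)$. That is, $\sum_{\nn(x) = v} \sgn \det W_x = \chi(S)$ for every regular value $v$ of $\nn$ (Hopf; see \cite[\S 6]{Mi1}).
\item[(T2)] An orientation-preserving smooth embedding of a closed ball of $\R^d$ into $\R^d$ is the restriction of the final map of an isotopy \cite[Chapter~8]{Hi}.
\item[(T3)] A smooth domain can be written as $D = \{f \leq 0\}$, where $f$ is smooth on $\R^d$, zero is a regular value, and the critical points in $D$ are nondegenerate and have distinct values.
If $m_k$ of them have index $k$, then $\chi(D) = \sum_k (-1)^k m_k$.
For $0 \leq k < d$, one can modify $f$ inside $D$ so as to add exactly two critical points, of indices $k$ and $k+1$ (see \cite[\S\S 2, 3, 8]{Mi2}).
\end{enumerate}

\section{Proofs of Theorem~\ref{thm:main}(a) and Theorem~\ref{thm:extremes}}\label{sec:necessity}

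We regard $(0,1)^d$ as a subset of $\T^d = \R^d/\Z^d$.
For a projection-valued measure $\E$ on $\T^d$ and a vector $f$, put $\nu_f(\Delta) = \langle \E(\Delta) f, f \rangle$.

The next lemma is the stationary representation of \cite{Lee} in $d$ dimensions, with the additional property (i).
The box averages in its proof follow \cite{OC}.

\begin{lemma}[Ergodic stationary representation]\label{lem:stationary}
Let $S \subset \T^d$ be a Borel set with a Riesz spectrum $\Lambda \subset \Z^d$.
There are a separable Hilbert space $\cK$, a projection-valued measure $\E$ on $\T^d$ acting on $\cK$, an orthogonal projection $Q$ on $\cK$, and a number $\rho < 1$ such that the following hold.
\begin{enumerate}
\item[(i)] The set $\Gamma = \{\theta : \E(\{\theta\}) \neq 0\}$ is a countable subgroup of $\T^d$, and $\E(\{\theta\})$ has rank one for each $\theta \in \Gamma$.
\item[(ii)] The projections $P_t = \E(S - t)$ satisfy $\|P_t - Q\| \leq \rho$ for all $t$ in a set $G \subset \T^d$ of full measure.
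\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{Step 1}.~An ergodic measure on the hull \\[1mm]
Let $\mathcal{F} c(x) = \sum_k c_k e^{-2\pi i k \cdot x}$, and let $P = \mathcal{F}^{-1} \one_S \mathcal{F}$ act on $\ell_2(\Z^d)$.
For $\omega \in \{0,1\}^{\Z^d}$, let $Q_\omega$ be multiplication by $\omega$.
Complex conjugation shows that $-\Lambda$ is also a Riesz spectrum.
Hence $P$ maps $\ell_2(\Lambda)$ isomorphically onto $\ran P$, and Lemma~\ref{lem:projections}(a) gives $\rho := \|P - Q_{\one_\Lambda}\| < 1$.

Let $(T^k \omega)_j = \omega_{j+k}$, and let $X$ be the closure of $\{T^k \one_\Lambda : k \in \Z^d\}$ in the product topology.
The operator $P$ commutes with shifts, and $\omega \mapsto Q_\omega$ is strongly continuous. Therefore
\begin{equation}\label{eq:hull}
 \|P - Q_\omega\| \leq \rho \quad \text{for all } \omega \in X .
\end{equation}
The invariant probability measures on $X$ form a nonempty compact convex set.
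Let $\mu$ be an extreme point, so that $\mu$ is ergodic.
Put $\cK = L^2(X,\mu)$, let $Q$ be multiplication by $\omega_0$, and define $\E$ by the spectral theorem:
\[
 f \circ T^k = \int_{\T^d} e^{2\pi i k \cdot \theta} \, d\E(\theta) f , \quad k \in \Z^d .
\]
The range of $\E(\{\theta\})$ is the corresponding joint eigenspace.
By ergodicity, every eigenfunction has constant modulus, and the quotient of two eigenfunctions with the same $\theta$ is constant.
The constant $1$ is an eigenfunction, and so are products and conjugates of eigenfunctions.
As $\cK$ is separable, (i) follows.

\medskip
\noindent\textbf{Step 2}.~Transfer of the estimate \\[1mm]
Fix $f \in \cK$ and $t \in \T^d$.
For $\omega \in X$, put $c^\omega_k = N^{-d/2} e^{2\pi i k \cdot t} f(T^k \omega)$ when $k \in \{1,\ldots,N\}^d$, and $c^\omega_k = 0$ otherwise.
The invariance of $\mu$ gives
\[
 \int_X \|c^\omega\|^2 \, d\mu = \|f\|^2 , \qquad
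 \int_X \langle Q_\omega c^\omega, c^\omega \rangle \, d\mu = \langle Q f, f \rangle .
\]
Let $\Phi_N(s) = N^{-d} \big| \sum_{k \in \{1,\ldots,N\}^d} e^{2\pi i k \cdot s} \big|^2$ be the Fej\'er kernel, and let $p_f(t) = \nu_f(S-t) = \langle P_t f, f \rangle$.
By the spectral theorem,
\[
 \int_X \langle P c^\omega, c^\omega \rangle \, d\mu
 = \int_S \int_{\T^d} \Phi_N(t + \theta - x) \, d\nu_f(\theta) \, dx
 = (\Phi_N * p_f)(t) .
\]
Thus \eqref{eq:hull} yields $|(\Phi_N * p_f)(t) - \langle Qf, f\rangle| \leq \rho \|f\|^2$.
Since $\Phi_N * p_f \to p_f$ in $L^1(\T^d)$, we obtain $|\langle (P_t - Q) f, f \rangle| \leq \rho \|f\|^2$ for almost every $t$.
Let $G$ be a set of full measure on which this holds for all $f$ in a countable dense subset of $\cK$.
The operator $P_t - Q$ is self-adjoint, so (ii) follows.
\end{proof}

The main step towards Theorem~\ref{thm:main}(a) is the following pairing, which holds in every dimension $d \geq 2$.

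\begin{proposition}\label{prop:pairing}
Let $S \subset \R^d$, $d \geq 2$, be a domain with $C^2$ boundary $\Sigma$ that has a Riesz spectrum.
Then there is a countable subgroup $\Gamma \subset \R^d$ with the following property.
For almost every $v \in \Sph^{d-1}$, both $v$ and $-v$ are regular values of $\nn$, and there is a bijection $x \mapsto x^*$ from $\nn^{-1}(v)$ onto $\nn^{-1}(-v)$ such that
\[
 x^* - x \in \Gamma \quad \text{and} \quad W_{x^*} = - W_x .
\]
\end{proposition}

To prove this, we let $t$ cross $\Sigma$ at a point $x$.
The projection $P_t$ gains one dimension for each point of $t + \Gamma$ that enters $S$, and loses one for each point that leaves.
For a suitable $x$ nothing else changes, and the gains must equal the losses.

\begin{proof}
By Lemma~\ref{lem:rounding}, we may assume that $S \subset (0,1)^d \subset \T^d$ has a Riesz spectrum in $\Z^d$.
We use the notation of Lemma~\ref{lem:stationary} and work on $\T^d$.
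The group in the statement will be the preimage of $\Gamma$ in $\R^d$.
Let $(f_j)_{j \geq 1}$ be an orthonormal basis of $\cK$ and put $\sigma = \sum_j 2^{-j} \nu_{f_j}$.
Then $\sigma(\Delta) = 0$ if and only if $\E(\Delta) = 0$.

\medskip
\noindent\textbf{Step 1}.~Choice of the direction \\[1mm]
For $x, y \in \Sigma$, write $x \sim y$ if $(\nn(y), W_y) = \pm(\nn(x), W_x)$, with the same sign in both entries.
Fix $\theta$, and let $x$ be a density point of $\Sigma \cap (\Sigma - \theta)$ with respect to surface measure on $\Sigma$.
We claim that $x \sim x + \theta$.

By Taylor's formula, if a $C^2$ function vanishes on a set of density one at a point, then its first and second derivatives vanish there.
Applying this to a local defining function of $\Sigma - \theta$, restricted to $\Sigma$, we see that the two hypersurfaces have the same tangent plane at $x$.
Now write both as graphs over this plane, and apply the same observation to the difference of the two functions.
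Their Hessians agree at $x$, which proves the claim.

Call $x \in \Sigma$ \emph{typical} if $x \sim x + \theta$ for $\sigma$-almost every $\theta \in \Sigma - x$.
By the claim, the Lebesgue density theorem, and Fubini's theorem, almost every point of $\Sigma$ is typical.
The Gauss map is a $C^1$ map between manifolds of equal dimension.
It therefore maps null sets to null sets, and its critical values form a null set.
Consequently, for almost every $v$, both $\pm v$ are regular values and every point of the finite sets $C_\pm = \nn^{-1}(\pm v)$ is typical.
Fix such a $v$ and put $C = C_+ \cup C_-$.

\medskip
\noindent\textbf{Step 2}.~The two limiting projections \\[1mm]
Let $x \in C$.
Since $x$ is typical and $x \sim y$ implies $y \in C$, we have
\begin{equation}\label{eq:null}
 \sigma\big( (\Sigma \setminus C) - x \big) = 0 .
\end{equation}
The set $G$ is dense, so we can choose $t_k^\pm \in G$ with $t_k^\pm = x \mp v/k + O(k^{-2})$.
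If $x + \theta \notin \Sigma$, then $\one_S(t_k^\pm + \theta) \to \one_{\inter S}(x + \theta)$.
If $y = x + \theta \in C$, then $t_k^\pm + \theta = y \mp v/k + O(k^{-2})$, and for large $k$ this point lies in $S$ exactly when $y \in C_\pm$.
The remaining $\theta$ form a $\sigma$-null set by \eqref{eq:null}.
Dominated convergence now gives the strong limits
\[
 P_{t_k^\pm} \longrightarrow \E(\inter S - x) + \E(C_\pm - x) .
\]
Both limits are within distance $\rho$ of $Q$.
By Lemma~\ref{lem:stationary}(i), the rank of $\E(C_\pm - x)$ is the number of points in $C_\pm \cap (x + \Gamma)$.
Lemma~\ref{lem:projections}(b) therefore yields
\[
 \#\big( C_+ \cap (x + \Gamma) \big) = \#\big( C_- \cap (x + \Gamma) \big) .
\]

This holds for every coset of $\Gamma$ that meets $C$, so there is a bijection $x \mapsto x^*$ from $C_+$ onto $C_-$ with $x^* - x \in \Gamma$.
The point $x^* - x$ is an atom of $\sigma$ and $x$ is typical, so $x \sim x^*$.
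Since $\nn(x^*) = -\nn(x)$, this means that $W_{x^*} = -W_x$.
\end{proof}

\begin{remark}
The criterion of \cite[Remark~6.4]{OC} requires a nonzero finite positive measure on $\Sigma$ that vanishes on $\Sigma \cap (\Sigma - \theta)$ for all $\theta \neq 0$.
There is no such measure if countably many of these intersections cover $\Sigma$.
This happens already for smooth Jordan curves.
An example is the boundary of a cross made of five equal squares, with all twelve corners rounded by congruent symmetric arcs.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
Take $v$ as in Proposition~\ref{prop:pairing}.
Applying (T1) at $-v$ and at $v$, we obtain
\[
 \chi(S) = \sum_{\nn(x) = v} \sgn \det W_{x^*}
 = (-1)^{d-1} \sum_{\nn(x) = v} \sgn \det W_x = (-1)^{d-1} \chi(S) .
\]
For even $d$ this gives $\chi(S) = 0$.
\end{proof}

The pairing restricts the geometry in odd dimensions as well.
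The next statement contains the result of \cite{OC} on convex domains, and also applies to mean convex domains and to solid tori of revolution with circular cross-section.

\begin{corollary}\label{cor:concave}
If a domain in $\R^d$, $d \geq 2$, with $C^2$ boundary has a Riesz spectrum, then all principal curvatures are negative at some boundary point.
\end{corollary}

\begin{proof}
Take $v$ as in Proposition~\ref{prop:pairing}, and let $x$ maximize $x \cdot v$ on the domain.
Then $\nn(x) = v$, and $W_x$ is positive semidefinite and invertible.
Hence $W_{x^*}$ is negative definite.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:extremes}(a)]
Each component $\Sigma_j$ of $\Sigma = \partial S$ encloses a bounded open set $U_j$.
Call $\Sigma_j$ \emph{outer} if $\nn$ points out of $U_j$.
Off $\Sigma$ we have $\one_S = \sum_j \pm \one_{U_j}$, with the plus sign for outer components, because both sides have the same jumps and vanish near infinity.
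If $\Sigma_j$ is not outer, then the points just outside $U_j$ belong to $S$, and hence to some other $U_k$.
In that case $\overline{U_j} \subset U_k$.
Thus every component that encloses the largest volume is outer.
Let $\Sigma_0$ be such a component.

Suppose that $S$ has a Riesz spectrum, and let $\Gamma$ be given by Proposition~\ref{prop:pairing}. Consider the closed sets
\[
 A_\theta = \{ x \in \Sigma_0 : x + \theta \in \Sigma, \ \nn(x+\theta) = -\nn(x) \}, \quad \theta \in \Gamma .
\]
Since $\nn(\Sigma_0) = \Sph^{d-1}$, the sets $\nn(A_\theta)$ cover almost all of the sphere.
Hence some $A_\theta$ has positive surface measure.
By analyticity, $\Sigma_0 + \theta$ and $\Sigma$ have the same germ at some point.
The set of such points is open and closed in $\Sigma_0 + \theta$, so $\Sigma_0 + \theta$ is a component of $\Sigma$.
It encloses the largest volume and is therefore outer.
This gives $\nn(x + \theta) = \nn(x)$ on $\Sigma_0$, contrary to $A_\theta \neq \emptyset$.
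\end{proof}

For part (b), semicontinuity of $\one_S$ replaces the one-sided limits used in \cite{Lee}.

\begin{proof}[Proof of Theorem~\ref{thm:extremes}(b)]
Suppose that $S$ has a Riesz spectrum, and apply Lemmas~\ref{lem:rounding} and~\ref{lem:stationary}.
If $S$ is open, we replace $S$, $P_t$, and $Q$ by $\T^d \setminus S$, $I - P_t$, and $I - Q$.
This preserves the boundary and the conclusions of Lemma~\ref{lem:stationary}.
We may thus assume that $S$ is closed in $\T^d$.

Since $\partial S$ has positive measure, there is a point $t \in \partial S \cap G$, and $t \in S$.
The complement of $S$ is open and has $t$ in its closure, so there are points $t_k \in G \setminus S$ with $t_k \to t$.
Let $h$ be a nonzero vector in $\ran \E(\{0\})$.
Then $P_t h = h$ and $P_{t_k} h = 0$.
By Lemma~\ref{lem:projections}(a), there is a nonzero $q \in \ran Q$ with $P_t q = h$.
Hence $P_{t_k} q = P_{t_k}(I - P_t) q$, and
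\[
 \|P_{t_k} q\|^2 = \int_{\T^d} \one_S(t_k + \theta) \big( 1 - \one_S(t + \theta) \big) \, d\nu_q(\theta) .
\]
Because $S$ is closed, the integrand tends to zero at every $\theta$. So $P_{t_k} q \to 0$.
On the other hand, $\|P_{t_k} q - q\| = \|(P_{t_k} - Q) q\| \leq \rho \|q\|$ with $\rho < 1$, a contradiction.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}(b)}\label{sec:sufficiency}

Throughout this section $d \geq 2$, and $B$ is the closed unit ball.
A \emph{lens} is a function on $\R^d$ which, in some orthonormal coordinates $(x', y) \in \R^{d-1} \times \R$, has the form
\begin{equation}\label{eq:lens}
 \one_{\{y < g_1(x')\}} - \one_{\{y < g_0(x')\}} ,
\end{equation}
where $g_0, g_1 \in C^\infty(\R^{d-1})$ and $g_1 - g_0$ has compact support.
Let $\cL$ be the additive group generated by the lenses, with functions identified when they agree almost everywhere.
We write $u \equiv u'$ if $u - u' \in \cL$.

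We will show that $\one_D \in \cL$ under the hypothesis of Theorem~\ref{thm:main}(b).
We will then cancel the periodization of each lens by a local deformation of the boundary.
The first lemma is a version of the standard fragmentation of an isotopy into small steps.

\begin{lemma}\label{lem:fragment}
Let $u : \R^d \times [0,1] \to \Z$ have compact support.
Assume that every point has a neighborhood on which $u$ is a finite integer combination of the constant $1$ and of functions $\one_{\{\varphi > 0\}}$, where $\varphi(x,t)$ is smooth and $\nabla_x \varphi \neq 0$ on $\{\varphi = 0\}$.
Then $u(\cdot, 0) \equiv u(\cdot, 1)$.
\end{lemma}

\begin{proof}
After shrinking the neighborhoods, the implicit function theorem lets us assume that each set $\{\varphi > 0\}$ has the form $\{y < g(x', t)\}$, in orthonormal coordinates that depend on the set.
Using a cutoff, we take $g$ to be smooth on $\R^{d-1} \times [0,1]$ with bounded first derivatives.

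Let $K$ be a compact set with $\supp u \subset K \times [0,1]$, and let $K'$ be a compact neighborhood of $K$.
Cover $K' \times [0,1]$ by finitely many of the above neighborhoods.
Choose smooth functions $\beta_1, \ldots, \beta_m \geq 0$, supported in $K'$, whose sum is at most $1$ everywhere and equals $1$ on $K$.
If their supports are small enough and $N$ is large, then each set $\supp \beta_j \times [k/N, (k+1)/N]$ lies in one neighborhood of the cover.
Put
\[
 \tau_{k,j} = (k + \beta_1 + \cdots + \beta_j)/N , \quad 0 \leq k < N, \ 0 \leq j \leq m .
\]
Then
\[
 u(x,1) - u(x,0) = \sum_{k=0}^{N-1} \sum_{j=1}^m \big[ u(x, \tau_{k,j}(x)) - u(x, \tau_{k,j-1}(x)) \big] .
\]
Fix a summand and write $\tau' = \tau_{k,j}$ and $\tau = \tau_{k,j-1}$.
On $\supp \beta_j$, the summand is an integer combination of functions
\begin{equation}\label{eq:smallstep}
 \one_{\{y < g(x', \tau'(x))\}} - \one_{\{y < g(x', \tau(x))\}} .
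\end{equation}
The same identity holds off $\supp \beta_j$, where both sides vanish.

The gradients of $\tau$ and $\tau'$ are $O(1/N)$.
For large $N$, the function $y - g(x', \tau(x', y))$ therefore has derivative at least $1/2$ in $y$, and likewise with $\tau'$.
So both sets in \eqref{eq:smallstep} are subgraphs of smooth functions of $x'$.
These functions agree outside the projection of $\supp \beta_j$, and hence \eqref{eq:smallstep} is a lens.
\end{proof}

In particular, the indicators of isotopic smooth domains are equivalent.
In fact, only the Euler characteristic matters.

\begin{lemma}\label{lem:euler}
For every smooth domain $D$ we have $\one_D \equiv \chi(D) \one_B$.
\end{lemma}

\begin{proof}
For $0 \leq k \leq d$, let $q_k(z) = -z_1^2 - \cdots - z_k^2 + z_{k+1}^2 + \cdots + z_d^2$.
Fix a smooth compactly supported $b \geq 0$ with $b(0) = 2$ and $|\nabla b(z)| < 2|z|$ for $z \neq 0$; a slowly decreasing function of $|z|^2$ will do.
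For $0 \leq s \leq 1$, the origin is the only critical point of $q_k + s b$, and its value is $2s$.
Define
\[
 w_k = \one_{\{q_k < 1\}} - \one_{\{q_k + b < 1\}} ,
\]
which vanishes outside $\supp b$.

Write $D = \{f \leq 0\}$ as in (T3).
By Lemma~\ref{lem:fragment}, the class of $\one_{\{f < c\}}$ modulo $\cL$ is constant as $c \leq 0$ varies in an interval without critical values.
Let $c$ be the value at a critical point of index $k$.
For small $r > 0$, the Morse lemma gives an embedding $\psi$ of a fixed closed ball, containing $\supp b$ in its interior, into $\inter D$ such that $f \circ \psi = c + r q_k$.
Reflecting a coordinate if necessary, we make $\psi$ orientation-preserving.
We also take $r$ so small that $c + r < 0$ and $[c-r, c+r]$ contains no other critical value.

Put $f_s = f + s r\, b \circ \psi^{-1}$, with the last term extended by zero.
The number $c - r$ is a regular value of every $f_s$, and $f_1$ has no critical value in $[c-r, c+r]$.
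Lemma~\ref{lem:fragment} gives
\[
 \one_{\{f < c-r\}} \equiv \one_{\{f_1 < c-r\}} \equiv \one_{\{f_1 < c+r\}} = \one_{\{f < c+r\}} - w_k \circ \psi^{-1} .
\]
By (T2) and Lemma~\ref{lem:fragment}, we have $w_k \circ \psi^{-1} \equiv w_k$.
Summing over the critical points, we find that
\[
 \one_D \equiv \sum_{k=0}^d m_k w_k .
\]
Apply this formula to $B$.
With $f = |x|^2 - 1$ it gives $\one_B \equiv w_0$.
After adding a pair of critical points as in (T3), it gives $w_k + w_{k+1} \equiv 0$.
Thus $w_k \equiv (-1)^k \one_B$, and the lemma follows from $\chi(D) = \sum_k (-1)^k m_k$.
\end{proof}

The parity of the dimension enters through the next lemma.

\begin{lemma}\label{lem:odd}
If $d$ is odd, then $\one_B \in \cL$.
\end{lemma}

The proof starts from the expression of a cube as an alternating sum of $2^d$ orthants, which is the simplest case of the Lawrence--Varchenko decomposition (see \cite{La}).
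We round each orthant in a manner that is the same for opposite vertices of the cube.
When the cube shrinks to a point, the terms from opposite vertices cancel.

\begin{proof}
\textbf{Step 1}.~Coordinates with smooth minima \\[1mm]
Let $\eta : \R \to [0,1]$ be smooth and even, with $\eta = 0$ on $[-1,1]$ and $\eta = 1$ off $(-2,2)$.
Let $\Psi$ be smooth and nondecreasing, with $\Psi = 0$ on $(-\infty,-1]$ and $\Psi(s) + \Psi(-s) = 1$.
For $z \in \R^d$ and $1 \leq i \leq d$, define
\begin{equation}\label{eq:kappa}
 \kappa_i(z) = \int_\R \Big[ \Psi\Big( \int_r^{z_i} \prod_{j=1}^d \eta(s - z_j) \, ds \Big) - \one_{\{r < 0\}} \Big] \, dr .
\end{equation}
Put $A = 4d + 1$.
The product equals $1$ off a set of measure at most $4d$.
The term with $\Psi$ therefore equals $1$ for $r \leq z_i - A$ and $0$ for $r \geq z_i + A$, so that
\begin{equation}\label{eq:kappa2}
 \kappa_i(z) = z_i - A + \int_{-A}^{A} \Psi\Big( \int_r^{0} \prod_{j=1}^d \eta(s + z_i - z_j) \, ds \Big) \, dr .
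\end{equation}
With $\ee = (1, \ldots, 1)$, we have the following properties.
\begin{enumerate}
\item[(K1)] Each $\kappa_i$ is smooth with bounded gradient, $|\kappa_i(z) - z_i| \leq A$, and $\kappa_i(z + s\ee) = \kappa_i(z) + s$.
\item[(K2)] The value $\kappa_i(z)$ is the same for all $z_j$ with $|z_j - z_i| \geq A + 2$, the other coordinates being fixed.
\item[(K3)] We have $\kappa_i(-z) = -\kappa_i(z)$.
\item[(K4)] If $z_i \leq z_j + 1$, then $\kappa_i(z) \leq \kappa_j(z)$.
\end{enumerate}
The first two can be read off from \eqref{eq:kappa2}.
Property (K3) follows from \eqref{eq:kappa} on replacing $r, s$ by $-r, -s$.
Property (K4) holds because the product in \eqref{eq:kappa} is nonnegative and vanishes on $[z_j, z_j + 1]$.

For nonempty $J \subset \{1, \ldots, d\}$, put $\kappa_J = \min_{i \in J} \kappa_i$.
By (K4), near any given point $z$ the function $\kappa_J$ coincides with $\kappa_j$, where $j \in J$ minimizes $z_j$.
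Hence $\kappa_J$ is smooth, and its derivative in the direction $\ee$ is $1$.

\medskip
\noindent\textbf{Step 2}.~A deformation starting from zero \\[1mm]
For $\eps \in \{\pm 1\}^d$, write $\eps x = (\eps_1 x_1, \ldots, \eps_d x_d)$. For $a \geq 0$, define
\begin{equation}\label{eq:ua}
 u_a(x) = \sum_{\eps \in \{\pm 1\}^d} \prod_{i=1}^d \Big( \one_{\{\kappa_i(\eps x + a \ee) > 0\}} - \frac{1 - \eps_i}{2} \Big) .
\end{equation}
Expanding the products gives a finite sum
\begin{equation}\label{eq:ua2}
 u_a = \sum_\alpha c_\alpha \one_{\{\psi_\alpha < a\}} ,
\end{equation}
with integers $c_\alpha$ independent of $a$.
Here $\alpha = (\eps, J)$ and $\psi_\alpha(x) = -\kappa_J(\eps x)$ is a smooth function without critical points.
For $J = \emptyset$ we set $\psi_\alpha = -\infty$, which gives a constant term.

Let $M = 2A + 2$.
We claim that $u_a(x) = 0$ if $|x_i| > a + M$ for some $i$.
Consider two sign vectors that differ only in $\eps_i$, and put $z = \eps x + a\ee$.
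For both of them $|z_i| > M$.
By (K1), the $i$th factor in \eqref{eq:ua} equals $\eps_i \one_{\{x_i > 0\}}$.
For $j \neq i$, the $j$th factor is the same for both vectors; this follows from (K1) if $|z_j| > A$, and from (K2) if $|z_j| \leq A$.
The two terms cancel, and the claim follows.

At $a = 0$, property (K3) shows that replacing $\eps$ by $-\eps$ changes the sign of each factor in \eqref{eq:ua}, except on a null set.
Since $d$ is odd, $u_0 = 0$ almost everywhere.
By \eqref{eq:ua2} and Lemma~\ref{lem:fragment}, we conclude that $u_a \in \cL$ for every $a \geq 0$.

\medskip
\noindent\textbf{Step 3}.~Identification for large $a$ \\[1mm]
Suppose that $\psi_\alpha(x) = a$.
Near $x$ we have $\psi_\alpha = -\kappa_j(\eps\, \cdot)$ for some $j$, and $\kappa_j(z) = 0$ at $z = \eps x + a\ee$.
Thus $|z_j| \leq A$, and (K2) gives $\partial_i \kappa_j(z) = 0$ whenever $|z_i| > M$.
Using (K1), we obtain
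\[
 x \cdot \nabla \psi_\alpha(x) = -\sum_{i=1}^d (z_i - a) \, \partial_i \kappa_j(z)
 = a - \sum_{|z_i| \leq M} z_i \, \partial_i \kappa_j(z) .
\]
The last sum is bounded independently of $x$ and $a$.
Fix $a > 0$ so large that the right side is always positive.
Since $\psi_\alpha(0) < a$, there is a function $g_\alpha : \Sph^{d-1} \to (0, \infty]$ with
\[
 \{\psi_\alpha < a\} = \{ r\xi : \xi \in \Sph^{d-1}, \ 0 \leq r < g_\alpha(\xi) \} .
\]
This function is lower semicontinuous, and by the implicit function theorem it is smooth near every point where it is finite.

Choose $R$ such that $u_a(x) = 0$ for $|x| \geq R$.
Let $\zeta$ be a smooth function with $\zeta(r) = r$ on $[0,R]$, which is strictly increasing on $[0,R+1]$ and constant on $[R+1, \infty]$.
Then $\zeta \circ g_\alpha$ is smooth and positive, so
\[
 D_\alpha = \{ r\xi : 0 \leq r \leq \zeta(g_\alpha(\xi)) \}
\]
is a smooth star-shaped domain.
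For $s < R+1$, the inequalities $\zeta(s) < \zeta(g_\alpha(\xi))$ and $s < g_\alpha(\xi)$ are equivalent.
Away from the boundaries of the $D_\alpha$, it follows that
\[
 \sum_\alpha c_\alpha \one_{D_\alpha}(\zeta(s)\xi) = u_a(s\xi) = u_a(\zeta(s)\xi) ,
\]
where the last two values are both zero if $s \geq R$.
For $|x| > \zeta(R+1)$ all the functions vanish.
Hence $u_a = \sum_\alpha c_\alpha \one_{D_\alpha}$ almost everywhere.

Finally, $\sum_\alpha c_\alpha = u_a(0) = 1$, since only $\eps = \ee$ contributes to \eqref{eq:ua} at the origin.
As $\chi(D_\alpha) = 1$, Lemma~\ref{lem:euler} gives $\one_B \equiv u_a \equiv 0$.
\end{proof}

It remains to turn the relation $\one_D \in \cL$ into a deformation of $D$.

\begin{proposition}\label{prop:realize}
Let $D$ be a smooth domain with $\one_D \in \cL$.
Then $D$ is isotopic to a smooth domain $S$ for which $\per \one_S$ is almost everywhere constant.
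\end{proposition}

\begin{proof}
\textbf{Step 1}.~From lenses to deformations of a half-space \\[1mm]
Let $H = \{x_d \leq 0\}$.
A \emph{bump} is a function $\one_{H'} - \one_H$, where $H'$ is isotopic to $H$.
We claim that every lens \eqref{eq:lens} is a difference of two bumps, almost everywhere.

The flow of the vector field $(g_1 - g_0)(x') \, \partial_y$, cut off for large $|y|$, carries $\{y \leq g_0\}$ onto $\{y \leq g_1\}$ and is supported in some ball $U$.
A rotation followed by a shear gives an orientation-preserving diffeomorphism of $\R^d$ that maps $H$ onto $\{y \leq g_0\}$.
Apply (T2) to its restriction to a ball containing the preimage of $U$.
This gives a set $H_0$, isotopic to $H$, that agrees with $\{y \leq g_0\}$ in $U$.
Let $H_1$ be the image of $H_0$ under the above flow.
The lens equals $\one_{H_1} - \one_{H_0}$ almost everywhere, which proves the claim.

\medskip
\noindent\textbf{Step 2}.~Domains with large flat faces \\[1mm]
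Let $h$ be a smooth convex function on $\R$ with $h = 0$ on $(-\infty,-1]$, $h > 0$ on $(-1,\infty)$, and $h(0) = 1$.
For $L \geq 2$, consider the rounded cube
\begin{equation}\label{eq:cube}
 K_L = \Big\{ x \in \R^d : \sum_{i=1}^d h(|x_i| - L) \leq 1 \Big\} .
\end{equation}
It is a smooth domain, and it agrees with $[-L,L]^d$ wherever at most one coordinate satisfies $|x_i| > L - 1$.

Let $L$ be an integer and $x \in (0,1)^d$.
Among the numbers $h(|x_i + k| - L)$, $k \in \Z$, exactly $2L - 2$ are zero, two are equal to $h(x_i - 1)$ and $h(-x_i)$, and the rest exceed $1$.
Counting the points of $K_L \cap (x + \Z^d)$ according to the number $j$ of nonzero terms in \eqref{eq:cube}, we get
\begin{equation}\label{eq:polynomial}
 \per \one_{K_L}(x) = (2L-2)^d + 2d(2L-2)^{d-1} + \sum_{j=2}^d (2L-2)^{d-j} p_j(x) ,
\end{equation}
where the functions $p_j$ do not depend on $L$.

Let $e_1$ be the first coordinate vector.
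Translate $D$ into $\{x_1 > 0\}$ so that a point minimizing $x_1$ lies on the first coordinate axis.
Push out a thin finger along the axis from this point, and inflate its tip to the convex body $K_2 - 2e_1$.
This makes $D$ isotopic to a smooth domain $(K_2 - 2e_1) \cup D'$, where $D' \subset \{x_1 > 0\}$ and $\overline{D'}$ meets $\{x_1 = 0\}$ only inside $\{|x| < 1\}$.
The sets
\[
 S_L = (K_L - Le_1) \cup D' , \quad L \geq 2 ,
\]
form a smooth family of smooth domains.
They are all isotopic to $D$, and so $\one_{S_L} \in \cL$.

\medskip
\noindent\textbf{Step 3}.~Cancellation \\[1mm]
From now on $L$ is an integer.
By \eqref{eq:polynomial}, modulo constant functions, $\per \one_{S_L}$ is a polynomial in $L$ of degree at most $d - 2$.
Newton's interpolation formula gives, almost everywhere,
\[
 \per \one_{S_L} = \mathrm{const} + \sum_{k=0}^{d-2} \binom{L-2}{k} \per v_k ,
 \qquad v_k = \sum_{j=0}^k (-1)^{k-j} \binom{k}{j} \one_{S_{2+j}} \in \cL .
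\]
Use Step~1 to write each $v_k$, once and for all, as an integer combination of bumps. Then
\begin{equation}\label{eq:bumps}
 \per \one_{S_L} + \sum_{l=1}^{n_L} s_l \per b_l = \mathrm{const} , \qquad n_L = O(L^{d-2}) ,
\end{equation}
where $s_l = \pm 1$ and the bumps $b_l$ belong to a finite list independent of $L$.
Choose $r$ so that the isotopies defining these bumps are supported in $\{|x| < r\}$.

The domain $S_L$ has flat faces in the hyperplanes $x_d = L$ and $x_d = -L$.
For large $L$, each of them contains the centers of at least $cL^{d-1}$ disjoint balls of radius $r$, with $c > 0$ independent of $L$, such that the centers lie in $\Z^d$ and $S_L$ agrees with a half-space in each ball.
Perform the isotopy defining $b_l$, translated to one of these balls.
On the upper face, this adds an integer translate of $b_l$ to $\one_{S_L}$.
On the lower face, where $S_L$ agrees almost everywhere with the complement of a translate of $H$, it adds an integer translate of $-b_l$.

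Take $L$ so large that $cL^{d-1} \geq n_L$.
We can then assign a separate ball to each $l$, on the upper face if $s_l = 1$ and on the lower face if $s_l = -1$.
The resulting smooth domain $S$ is isotopic to $D$, and $\per \one_S$ is almost everywhere constant by \eqref{eq:bumps}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
By Lemma~\ref{lem:euler}, we have $\one_D \equiv \chi(D) \one_B$.
The right side is zero if $\chi(D) = 0$, and it belongs to $\cL$ if $d$ is odd, by Lemma~\ref{lem:odd}.
Proposition~\ref{prop:realize} and Lemma~\ref{lem:multitile} now give a smooth domain that is isotopic to $D$ and has a Riesz spectrum.
The last assertion of Theorem~\ref{thm:main} follows from (a) and (b), since isotopies preserve smoothness and the Euler characteristic.
\end{proof}

\section{Concluding remarks}\label{sec:conclusion}

Theorem~\ref{thm:main} is a classification of isotopy types.
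Within an admissible type, the existence of a Riesz spectrum depends on the geometry.
For instance, when $d = 2$, formula \eqref{eq:polynomial} shows that the integer translates of the smooth annulus $K_3 \setminus \inter K_2$ cover almost every point exactly $20$ times.
This annulus has a Riesz spectrum, while a round annulus has none \cite{Wan}.
We do not characterize the individual smooth domains with Riesz spectra.
We also do not know whether Theorem~\ref{thm:main}(a) holds for $C^1$ boundaries, where typical fibers of the Gauss map may be infinite.

\begin{remark}
For $d = 3$, Lemma~\ref{lem:odd} has a classical geometric counterpart.
By Smale's theorem \cite{Sm}, the round sphere can be deformed through immersions into the double cover of Boy's surface, whose two sheets have opposite orientations and cancel.
Formula \eqref{eq:ua} produces such a cancellation in every odd dimension, using integer combinations of hypersurfaces in place of a single immersion.
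\end{remark}

\begin{remark}
The assumption that $S$ is open or closed cannot be dropped from Theorem~\ref{thm:extremes}(b).
If $F \subset (0,1)$ is a Cantor set of positive measure, then $F \cup (((0,1) \setminus F) + 1)$ has boundary of positive measure, and the integer exponentials form an orthonormal basis on it.
This set has interior points.
Our argument does not decide whether a bounded nowhere dense set that is not closed can have a Riesz spectrum, so the question of \cite{KLM} is answered here only for sets that are closed up to a null set.
\end{remark}

\begin{thebibliography}{99}

\bibitem{ASS} J. Avron, R. Seiler, and B. Simon, \emph{The index of a pair of projections}, J. Funct. Anal. \textbf{120} (1994), 220--237.

\bibitem{DL} A. Debernardi and N. Lev, \emph{Riesz bases of exponentials for convex polytopes with symmetric faces}, J. Eur. Math. Soc. \textbf{24} (2022), 3017--3029.

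\bibitem{GL} S. Grepstad and N. Lev, \emph{Multi-tiling and Riesz bases}, Adv. Math. \textbf{252} (2014), 1--6.

\bibitem{Hi} M. W. Hirsch, \emph{Differential Topology}, Springer, 1976.

\bibitem{IK} A. Iosevich and M. N. Kolountzakis, \emph{Periodicity of the spectrum in dimension one}, Anal. PDE \textbf{6} (2013), 819--827.

\bibitem{Ko} M. N. Kolountzakis, \emph{Multiple lattice tiles and Riesz bases of exponentials}, Proc. Amer. Math. Soc. \textbf{143} (2015), 741--747.

\bibitem{KLM} M. N. Kolountzakis, N. Lev, and M. Matolcsi, \emph{Spectral sets and weak tiling}, Sampl. Theory Signal Process. Data Anal. \textbf{21} (2023).

\bibitem{KN15} G. Kozma and S. Nitzan, \emph{Combining Riesz bases}, Invent. Math. \textbf{199} (2015), 267--285.

\bibitem{KN16} G. Kozma and S. Nitzan, \emph{Combining Riesz bases in $\R^d$}, Rev. Mat. Iberoam. \textbf{32} (2016), 1393--1406.

\bibitem{KNO} G. Kozma, S. Nitzan, and A. Olevskii, \emph{A set with no Riesz basis of exponentials}, Rev. Mat. Iberoam. \textbf{39} (2023), 2007--2016.

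\bibitem{La} J. Lawrence, \emph{Polytope volume computation}, Math. Comp. \textbf{57} (1991), 259--271.

\bibitem{Lee} D. G. Lee, \emph{Countable unions of intervals without Riesz spectra}, preprint, 2026, arXiv:2610.40400.

\bibitem{LR} Yu. Lyubarskii and A. Rashkovskii, \emph{Complete interpolating sequences for Fourier transforms supported by convex symmetric polygons}, Ark. Mat. \textbf{38} (2000), 139--170.

\bibitem{Mi1} J. Milnor, \emph{Topology from the Differentiable Viewpoint}, University Press of Virginia, 1965.

\bibitem{Mi2} J. Milnor, \emph{Lectures on the $h$-Cobordism Theorem}, Princeton University Press, 1965.

\bibitem{OC} J. Ortega-Cerd\`a, \emph{There are no Riesz bases of exponentials in balls and triangles}, preprint, 2026, arXiv:2609.18426.

\bibitem{Sm} S. Smale, \emph{A classification of immersions of the two-sphere}, Trans. Amer. Math. Soc. \textbf{90} (1959), 281--290.

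\bibitem{Wan} Z. Wan, \emph{Sets with no Riesz bases of exponentials}, preprint, 2026, arXiv:2609.16674.

\end{thebibliography}

\end{document}
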